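\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\Hb}{\overline{H}{}}
\newcommand{\const}{\mathrm{const.}\,}

\begin{document}

\title[Sharp pinching in the Dodziuk--Singer conjecture]{Sharp pinching in the Dodziuk--Singer conjecture and in reduced $L^p$ cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Dodziuk and Singer conjectured that the space of $L^2$ harmonic $k$-forms on a negatively pinched Hadamard $n$-manifold is zero for $k\neq n/2$ and infinite-dimensional for $k=n/2$. M.~Anderson disproved the first assertion with a warped product that expands at two different rates. We use this mechanism to disprove the second assertion, and we find the exact pinching at which each of them fails. In particular, in every even dimension $n\geq4$ there is a Hadamard manifold with $-n^2/(n-2)^2\leq K\leq-1$ that carries no nonzero $L^2$ harmonic form of any degree, and this constant is optimal. We solve the same problem for reduced $L^p$ cohomology in all degrees and for all $1<p<\infty$.
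\end{abstract}

\maketitle

\section{Introduction}

This paper determines how much pinching of the curvature is needed for each of the two assertions of the Dodziuk--Singer conjecture. In particular, we show that the assertion about the middle degree, which the counterexamples of Anderson \cite{And} leave aside, is false in every even dimension $n\geq4$.

We first recall the conjecture and what is known about it. Given $a\geq1$, we call a Riemannian manifold $M^n$ \emph{$a$-pinched} if it is complete and simply connected and its sectional curvature satisfies
\[
-a^2\leq K\leq-1.
\]
Let $\mathcal H^k(M)$ be the space of $L^2$ harmonic $k$-forms. The conjecture (see \cite{Dod}, \cite{And}) states that for every such $M$,
\begin{align}
\mathcal H^k(M)&=0 &&\text{if } k\neq n/2,\label{DS1}\\
\dim\mathcal H^{k}(M)&=\infty &&\text{if } k=n/2.\label{DS2}
\end{align}
By Atiyah's $L^2$ index theorem, these two statements would give the strict sign of the Euler characteristic predicted by Hopf for closed negatively curved manifolds of even dimension (see \cite{Luck}). Both were proved by Dodziuk \cite{Dod} for rotationally symmetric metrics and by Gromov \cite{Gromov} for K\"ahler metrics.

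Let $0<k<n/2$. Donnelly and Xavier \cite{DX} proved \eqref{DS1} under a pinching condition, which was later relaxed to $a<(n-k-1)/k$ (see \cite{BB}). In $1985$, Anderson \cite{And} showed that \eqref{DS1} can fail when $a>n-2k$. These two bounds agree only if $k=1$ or $n=2k+1$. The three-dimensional example was taken up by Lichtenfelz \cite{Li}, who compared the decay of its harmonic $1$-forms with the growth of the warping function. He proved that infinitely many of them lie in $W^{1,2}\cap W^{1,4}$, and deduced nonuniqueness for the Navier--Stokes equations.

It is natural to allow other exponents than $2$. For $1<p<\infty$, let $\Hb^{k,p}(M)$ be the \emph{reduced $L^p$ cohomology}: the closed $L^p$ forms of degree $k$, modulo the $L^p$ closure of the differentials of smooth compactly supported forms. By the Hodge--Kodaira decomposition, $\Hb^{k,2}(M)\cong\mathcal H^k(M)$. For $1\leq k\leq n-1$, set
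\begin{equation}\label{mu}
\mu_1=\frac{n-k-1}{k(p-1)},\qquad \mu_2=\frac{(k-1)(p-1)}{n-k},\qquad \mu=\max\{\mu_1,\mu_2\}.
\end{equation}
The positive results can be collected in one statement.

\begin{theorem}\label{thm_known}
Let $M^n$ be $a$-pinched, $1\leq k\leq n-1$ and $1<p<\infty$.
\begin{enumerate}
\item[(i)] If $a\leq\mu$, then $\Hb^{k,p}(M)=0$.
\item[(ii)] If $a\mu<1$, then $\Hb^{k,p}(M)$ is infinite-dimensional.
\end{enumerate}
\end{theorem}

Part (i) is due to Pansu \cite{Pansu}; see Stern \cite{Stern} for another approach. Part (ii) follows from the method of Gol'dshtein and Troyanov \cite{GT}, who worked with a lower bound on the Ricci curvature. We claim no novelty for Theorem \ref{thm_known}, and include a proof in order to have both parts with their exact constants.

As is pointed out in \cite{GT}, a gap remains between the vanishing and the nonvanishing results once $a>1$. Pansu showed that his companion theorem, on the \emph{torsion} of $L^p$ cohomology, is optimal, but torsion is precisely the part that $\Hb^{k,p}$ discards. Our main result is that both behaviors occur at every point of the gap, so that neither part of Theorem \ref{thm_known} can be improved for any $n$, $k$ and $p$.

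\begin{theorem}\label{thm_main}
Let $1\leq k\leq n-1$, $1<p<\infty$ and $a\geq1$.
\begin{enumerate}
\item[(i)] If $a>\mu$, there is an $a$-pinched $n$-manifold whose space $\Hb^{k,p}$ is infinite-dimensional.
\item[(ii)] If $a\mu\geq1$, there is an $a$-pinched $n$-manifold whose space $\Hb^{k,p}$ is zero.
\end{enumerate}
\end{theorem}

Both constructions rest on the mechanism of \cite{And} and \cite{Li}. Some directions expand like $e^{r}$ and others like $e^{cr}$, and integrability is decided by comparing the decay of a form with the growth of the volume. For (i), we replace Anderson's hyperbolic base of dimension $2k$ by one of dimension $k+1$. There are then exactly $k$ fast directions, and a $k$-form can use all of them. For (ii), we turn the mechanism around: with exactly $k$ slow directions, the corresponding component of a closed $L^p$ form must vanish at infinity. This controls only one component, and the main new step is to keep changing the set of slow directions on longer and longer intervals.

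Such changes cannot be avoided. With constant rates one obtains the solvable groups $\R^{n-1}\rtimes\R$, whose $L^p$ cohomology is studied in \cite{Pansu99}, \cite{Pansu}, \cite{Seq} and \cite{BR}. For $k=1$, and for $(n,k,p)=(4,2,2)$, our construction for (ii) essentially reduces to one of these groups, and we do not claim these two cases as new. However, constant rates never give a counterexample to \eqref{DS2} with $a<2$ (see the final remark of the paper), whereas the true threshold tends to $1$ as $n\to\infty$.

Taking $p=2$ in Theorems \ref{thm_known} and \ref{thm_main} gives the sharp form of both halves of the conjecture.

\begin{theorem}\label{thm_DS}
Let $a\geq1$.
\begin{enumerate}
\item[(i)] Let $0<k<n/2$. Then \eqref{DS1} holds in degree $k$ on all $a$-pinched $n$-manifolds if and only if $a\leq(n-k-1)/k$.
\item[(ii)] Let $n\geq4$ be even. Then \eqref{DS2} holds on all $a$-pinched $n$-manifolds if and only if $a<n/(n-2)$. For $a=n/(n-2)$, there is an $a$-pinched $n$-manifold with $\mathcal H^j=0$ for every $j$.
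\end{enumerate}
\end{theorem}

These results concern Hadamard manifolds with no group action assumed. We make no claim about universal covers of closed manifolds.

In Section \ref{sec:2} we construct the two families of manifolds and bound their curvature. Section \ref{sec:3} contains the estimates on differential forms and the proofs of the three theorems.

\section{The construction of $X_c$ and $Y$}\label{sec:2}

From now on, $m=n-1$, $l=n-k-1$ and $p'=p/(p-1)$. We fix a smooth function $\chi:\R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. All manifolds are oriented and complete, and $Z^{k,p}(M)$ denotes the space of $L^p$ forms of degree $k$ that are closed in the sense of distributions. The following standard duality (cf.\ \cite{Pansu}) spares us from solving any elliptic equation.

\begin{lem}\label{lem_dual}
The pairing $(\alpha,\beta)\mapsto\int_M\alpha\wedge\beta$ on $Z^{k,p}(M)\times Z^{n-k,p'}(M)$ induces a nondegenerate pairing of $\Hb^{k,p}(M)$ with $\Hb^{n-k,p'}(M)$.
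\end{lem}

\begin{proof}
The pairing identifies the $L^{p'}$ forms of degree $n-k$ with the dual of the $L^p$ forms of degree $k$. By definition, $Z^{n-k,p'}$ is the annihilator of the differentials of smooth compactly supported $(k-1)$-forms. By the Hahn--Banach theorem, the class of $\alpha$ is zero exactly when $\alpha$ annihilates $Z^{n-k,p'}$. The same holds with $\alpha$ and $\beta$ interchanged.
\end{proof}

Thus both spaces are zero if the pairing vanishes, and both are infinite-dimensional if it has infinite rank. Replacing $(k,p)$ by $(n-k,p')$ interchanges $\mu_1$ and $\mu_2$. We may therefore assume throughout that
\begin{equation}\label{normal}
\mu=\mu_1=\frac{l}{k(p-1)}\geq\mu_2 .
\end{equation}

Our metrics have the form $dt^2+\sum_i f_i(t)^2g_i$, where $g_i$ has constant curvature $\epsilon_i$. The usual warped product computation (cf.\ \cite{Pete}) shows that the curvature operator is diagonal on the coordinate planes of an adapted orthonormal frame. The curvatures of these planes are
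\begin{equation}\label{curv}
-\frac{f_i''}{f_i},\qquad -\frac{f_i'f_j'}{f_if_j}\quad(i\neq j),\qquad \frac{\epsilon_i-(f_i')^2}{f_i^2},
\end{equation}
the last one occurring only for factors of dimension at least $2$. Every sectional curvature is a convex combination of these numbers.

\subsubsection*{The manifold $X_c$}
Assume $l\geq1$ and let $c\geq1$. Let $g_c$ be the metric of the hyperbolic space $\Hyp^k(-c^2)$, which is the real line if $k=1$. Using polar coordinates in the second factor, we equip $X_c=\Hyp^k(-c^2)\times\R^{l+1}$ with
\begin{equation}\label{metric_X}
g=dr^2+\cosh^2(cr)\,g_c+\sinh^2(r)\,g_{S^l}.
\end{equation}
The first two terms describe a half-space of $\Hyp^{k+1}(-c^2)$, in which $r$ is the distance to the boundary. For $k=l=1$ and $c=2$, this is the manifold studied in \cite{Li}.

\begin{lem}\label{lem_X}
The manifold $X_c$ is $c$-pinched.
\end{lem}

\begin{proof}
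The metric is a warped product with base $\Hyp^{l+1}(-1)$, fiber $\Hyp^k(-c^2)$ and smooth positive warping function $\cosh(cr)$. Hence it is smooth and complete, and $X_c$ is diffeomorphic to $\R^n$. The numbers \eqref{curv} are $-c^2$, $-1$ and $-c\tanh(cr)/\tanh(r)$. The last one lies in $[-c^2,-c]$, because $\tanh r\leq\tanh(cr)\leq c\tanh r$. The bounds extend to $r=0$ by continuity.
\end{proof}

\subsubsection*{The manifold $Y$}
Assume now that $0<\mu<1$, so that $l\geq1$, and set
\begin{equation}\label{def_c}
c=\frac1\mu=\frac{k(p-1)}{l}>1 .
\end{equation}
We call the case $n=2k$, $p=2$ \emph{critical}. Define
\[
W=\{2,\dots,m\}\ \text{ in the critical case},\qquad W=\{1,\dots,m\}\ \text{ otherwise}.
\]
In both cases $|W|\geq k$. For the rest of this section, $I$ denotes a subset of $W$ with $k$ elements and $J$ a subset of $W$ with $k-1$ elements.

\begin{lem}\label{lem_delta}
There is $\delta>0$ such that $1-(c-1)|J\setminus I|\geq\delta$ for all $I$ and $J$.
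\end{lem}

\begin{proof}
If $k=1$, then $J$ is empty. Let $k\geq2$ and $h=\min\{k-1,l\}$. By \eqref{normal},
\[
c^2\leq\frac1{\mu_1\mu_2}=\Big(1+\frac1{k-1}\Big)\Big(1+\frac1l\Big)\leq\Big(1+\frac1h\Big)^2 .
\]
Hence $(c-1)h\leq1$. Equality requires $k-1=l$ and $\mu_1=\mu_2$, which means $n=2k$ and $p=2$. Now $|J\setminus I|\leq\min\{k-1,|W|-k\}$. This minimum is $h$ in the noncritical case and $h-1$ in the critical case. Either way, $(c-1)|J\setminus I|<1$.
\end{proof}

We take $Y=\R\times\R^m$ with a metric
\begin{equation}\label{metric_Y}
g=dt^2+\sum_{i=1}^m e^{2b_i(t)}dx_i^2 .
\end{equation}
For $E\subseteq\{1,\dots,m\}$, write $dx_E$ for the ordered wedge product of the $dx_i$ with $i\in E$, and put
\begin{equation}\label{weight}
w_E(t)=\exp\Big(\frac1p\sum_{i=1}^m b_i(t)-\sum_{i\in E}b_i(t)\Big).
\end{equation}
The $L^p$ norm of $f\,dx_E$ on the slice $\{t\}\times\R^m$ is then $w_E(t)\|f\|_{L^p(\R^m)}$.

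\begin{lem}\label{lem_Y}
There are smooth functions $b_i$, with $b_i(t)=t$ for $t\leq0$ and $b_i'\geq1$ everywhere, such that $Y$ is $c$-pinched and
\begin{align}
\int_0^\infty w_I(t)^p\,dt&=\infty &&\text{for all } I,\label{wI}\\
w_J(s)&\leq\const e^{-\delta(t-s)/2}\,w_J(t) &&\text{for all } J \text{ and } 0\leq s\leq t.\label{wJ}
\end{align}
\end{lem}

\begin{proof}
Choose a sequence $I_1,I_2,\dots$ in which every $I$ occurs infinitely often. Let $\rho_i^0=1$, and for $j\geq1$ let $\rho_i^j=1$ if $i\in I_j$ and $\rho_i^j=c$ otherwise. By \eqref{def_c},
\begin{equation}\label{trace}
\sum_{i=1}^m\rho_i^j=k+lc=kp\qquad(j\geq1).
\end{equation}
Put $C_0=2mc$ and $L=1+2C_0/\delta$. We will choose times $0=T_0<T_1<\cdots$ with $T_j-T_{j-1}\geq L$, and we call $[T_{j-1},T_j]$ the $j$-th stage. Define $\kappa_i=1$ for $t\leq0$, and on the $j$-th stage
\[
\kappa_i(t)=(\rho_i^{j-1})^2+\chi(t-T_{j-1}+1)\big((\rho_i^j)^2-(\rho_i^{j-1})^2\big).
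\]
Then $\kappa_i$ is smooth and takes values in $[1,c^2]$. Let $\lambda_i$ solve
\[
\lambda_i'+\lambda_i^2=\kappa_i,\qquad \lambda_i=1\ \text{ for } t\leq0,
\]
and let $b_i(t)=\int_0^t\lambda_i$. The constants $1$ and $c$ are a subsolution and a supersolution of this equation, so $\lambda_i$ exists for all $t$ and $1\leq\lambda_i\leq c$. The numbers \eqref{curv} are $-\kappa_i$ and $-\lambda_i\lambda_{i'}$, all of which lie in $[-c^2,-1]$. The metric is complete, since $t$ is $1$-Lipschitz and $g$ is comparable to the Euclidean metric on each slab $|t|\leq T$. Thus $Y$ is $c$-pinched.

On $[T_{j-1}+1,T_j]$ we have $(\lambda_i-\rho_i^j)'=-(\lambda_i+\rho_i^j)(\lambda_i-\rho_i^j)$, so $|\lambda_i-\rho_i^j|\leq c\,e^{-2(t-T_{j-1}-1)}$ there. The integral of $|\lambda_i-\rho_i^j|$ over the $j$-th stage is therefore at most $2c$, whatever the length of the stage. Together with \eqref{trace}, this gives, for $s\leq t$ in the $j$-th stage,
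\begin{equation}\label{stage}
\Big|\log\frac{w_E(t)}{w_E(s)}-\big(k-|E|-(c-1)|E\setminus I_j|\big)(t-s)\Big|\leq C_0 .
\end{equation}

Take $E=I_j$ in \eqref{stage}. Then $w_{I_j}\geq e^{-C_0}w_{I_j}(T_{j-1})$ on the $j$-th stage, and the right-hand side depends only on the earlier stages. We can thus choose $T_j$ inductively so that the integral of $w_{I_j}^p$ over the $j$-th stage is at least $1$. This proves \eqref{wI}.

Next take $E=J$. By Lemma \ref{lem_delta}, the coefficient of $t-s$ in \eqref{stage} is at least $\delta$. An interval $[s,t]\subset[0,\infty)$ meets at most $2+(t-s)/L$ stages, so
\[
\log\frac{w_J(t)}{w_J(s)}\geq\delta(t-s)-C_0\Big(2+\frac{t-s}L\Big)\geq\frac\delta2(t-s)-2C_0 .
\]
This is \eqref{wJ}.
\end{proof}

\section{$L^p$ estimates}\label{sec:3}

We now estimate the pairing of Lemma \ref{lem_dual} on $X_c$, on $Y$, and finally on an arbitrary pinched manifold. We use the following case of Young's inequality: if $\varepsilon>0$ and $F\in L^p(t_0,\infty)$, then
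\begin{equation}\label{young}
s\longmapsto\int_s^\infty e^{-\varepsilon(t-s)}F(t)\,dt\quad\text{belongs to } L^p(t_0,\infty).
\end{equation}

\subsubsection*{Estimates on $X_c$}

\begin{lem}\label{lem_nonzero}
If $l<(p-1)kc<l+pc$, then $\Hb^{k,p}(X_c)$ is infinite-dimensional.
\end{lem}

\begin{proof}
Let $\omega$ and $\sigma$ be the volume forms of $\Hyp^k(-c^2)$ and $S^l$. For $\varphi,\psi\in C_c^\infty(\Hyp^k(-c^2))$, consider the smooth closed forms
\[
\alpha=\varphi\,\omega,\qquad\beta=d\big(\chi(r)\psi\,\sigma\big)
\]
on $X_c$, of degrees $k$ and $l+1=n-k$. The volume density is $\cosh^k(cr)\sinh^l(r)$, which is comparable to $e^{(kc+l)r}$ for $r\geq2$. In that region,
\[
|\alpha|\leq\const e^{-kcr},\qquad|\beta|=|d\psi\wedge\sigma|\leq\const e^{-(c+l)r},
\]
and both forms are supported over a compact subset of $\Hyp^k(-c^2)$. Hence $\alpha\in L^p$ if $pkc>kc+l$, and $\beta\in L^{p'}$ if $p'(c+l)>kc+l$. These are the two inequalities in the hypothesis. Since $\omega\wedge d\psi=0$,
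\[
\int_{X_c}\alpha\wedge\beta=\int_{X_c}\varphi\psi\,\chi'(r)\,\omega\wedge dr\wedge\sigma=\pm\operatorname{vol}(S^l)\int_{\Hyp^k(-c^2)}\varphi\psi\,\omega .
\]
This pairing has infinite rank, and Lemma \ref{lem_dual} applies.
\end{proof}

\subsubsection*{Estimates on $Y$}
Let $\alpha\in Z^{k,p}(Y)$ and $\beta\in Z^{n-k,p'}(Y)$. Our goal is to show that $\int_Y\alpha\wedge\beta=0$.

We first localize in frequency. Let $\phi\in C_c^\infty(\R)$ be even and equal to $1$ near $0$. Let $P_\nu$ be the Fourier multiplier on $\R^m$ with symbol $\phi(|\xi|/\nu)\big(1-\phi(\nu\xi_m)\big)$. As $\nu\to\infty$, the multiplier $\phi(|\xi|/\nu)$ is an approximate identity. The multiplier $\phi(\nu\xi_m)$ is convolution in $x_m$ with a kernel whose $L^1$ norm is fixed and whose $L^p$ norm tends to $0$, so it tends strongly to $0$ on $L^p(\R^m)$. Hence the $P_\nu$ are uniformly bounded and tend strongly to the identity on $L^p(\R^m)$, and likewise on $L^{p'}(\R^m)$.

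Let $P_\nu$ act on the coefficients of forms on $Y$. It commutes with $d$. Since the metric depends only on $t$, dominated convergence gives $P_\nu\alpha\to\alpha$ in $L^p(Y)$ and $P_\nu\beta\to\beta$ in $L^{p'}(Y)$. We may therefore assume that the coefficients of $\alpha$ and $\beta$ have Fourier transforms in $x$ supported in a fixed compact subset of $\{\xi_m\neq0\}$. All forms on $\R^m$ used below have this property. On such forms, $\partial_1,\dots,\partial_m$ and $\partial_m^{-1}$ are convolutions with Schwartz functions. They are bounded on $L^p$ and $L^{p'}$, and we can integrate by parts between these two spaces.

Write $\alpha=\alpha_0+dt\wedge\alpha_1$ and $\beta=\beta_0+dt\wedge\beta_1$, where $\alpha_i(t)$ and $\beta_i(t)$ are forms on $\R^m$, and let $d_x$ be the differential of $\R^m$. Closedness means that
\begin{equation}\label{closed}
d_x\alpha_0=0,\quad\partial_t\alpha_0=d_x\alpha_1,\qquad d_x\beta_0=0,\quad\partial_t\beta_0=d_x\beta_1 .
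\end{equation}
In particular, $\alpha_0$ and $\beta_0$ are locally absolutely continuous in $t$, with values in $L^p$ and $L^{p'}$ respectively. We denote by $\|\cdot\|_{t,p}$ the $L^p$ norm on the slice $\{t\}\times\R^m$ with its induced metric. For $\gamma=\sum\gamma_E\,dx_E$, it is comparable to $\sum w_E(t)\|\gamma_E\|_{L^p(\R^m)}$, uniformly in $t$.

\begin{lem}\label{lem_theta}
There are $(k-1)$-forms $\theta(t)$ on $\R^m$, $t\geq0$, such that $\|\theta\|_{t,p}$ and $\|d_x\theta\|_{t,p}$ belong to $L^p(0,\infty)$, and $(\alpha_0-d_x\theta)_I=0$ for every $I\subseteq W$ with $|I|=k$.
\end{lem}

\begin{proof}
For $J\subseteq W$ with $|J|=k-1$, put
\[
\theta_J(s)=-\int_s^\infty(\alpha_1)_J(t)\,dt,
\]
and let the other components of $\theta$ be zero. By \eqref{wJ},
\[
w_J(s)\int_s^\infty\|(\alpha_1)_J(t)\|_{L^p(\R^m)}\,dt\leq\const\int_s^\infty e^{-\delta(t-s)/2}\|\alpha_1\|_{t,p}\,dt .
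\]
Thus the integral defining $\theta_J$ converges in $L^p(\R^m)$, and $\|\theta\|_{t,p}\in L^p(0,\infty)$ by \eqref{young}. For $t\geq0$ and $i\notin J$ we have $w_{J\cup\{i\}}=e^{-b_i}w_J\leq w_J$. Since the $\partial_i$ are bounded, $\|d_x\theta\|_{t,p}\leq\const\|\theta\|_{t,p}$.

Let $I\subseteq W$. The $I$-component of the differential of a $(k-1)$-form involves only its components with $J\subset I$. For these, $\partial_t\theta_J=(\alpha_1)_J$. By \eqref{closed}, the function $f=(\alpha_0-d_x\theta)_I\in L^p(\R^m)$ does not depend on $t$. Moreover,
\[
\|f\|_{L^p(\R^m)}^p\int_0^\infty w_I^p\,dt\leq\const\int_0^\infty\|\alpha_0-d_x\theta\|_{t,p}^p\,dt<\infty .
\]
By \eqref{wI}, $f=0$.
\end{proof}

\begin{lem}\label{lem_zero}
$\Hb^{k,p}(Y)=0$.
\end{lem}

\begin{proof}
Let $Q=\partial_m^{-1}\iota_m$, where $\iota_m$ is interior multiplication by $\partial/\partial x_m$. By Cartan's formula, $d_xQ+Qd_x$ is the identity. For a closed $L^p$ form $u$ of degree $k$ and a closed $L^{p'}$ form $v$ of degree $n-k$ on $\R^m$, define
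\[
\Lambda(u,v)=\int_{\R^m}Qu\wedge v .
\]
Integration by parts gives, for $\zeta\in L^p$ and $\zeta'\in L^{p'}$ of the appropriate degrees,
\begin{equation}\label{link}
\Lambda(d_x\zeta,v)=\int_{\R^m}\zeta\wedge v,\qquad\Lambda(u,d_x\zeta')=(-1)^k\int_{\R^m}u\wedge\zeta' .
\end{equation}
The function $G(t)=\Lambda(\alpha_0(t),\beta_0(t))$ is locally absolutely continuous. By \eqref{closed} and \eqref{link},
\[
G'(t)=\int_{\R^m}\big(\alpha_1\wedge\beta_0+(-1)^k\alpha_0\wedge\beta_1\big).
\]
On the other hand, $\alpha\wedge\beta=dt\wedge\big(\alpha_1\wedge\beta_0+(-1)^k\alpha_0\wedge\beta_1\big)$. Hence $G'\in L^1(\R)$ and $\int_Y\alpha\wedge\beta=\int_\R G'\,dt$. This last integral is zero provided that $G\in L^1(\R)$, which we now verify.

For $t\leq0$, all $b_i$ equal $t$. Since $Q$ is bounded and lowers the degree by one,
\[
|G(t)|\leq\const e^{t}\|\alpha_0\|_{t,p}\|\beta_0\|_{t,p'} .
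\]
This is integrable on $(-\infty,0]$ by H\"older's inequality.

Let $t\geq0$. In the noncritical case, Lemma \ref{lem_theta} says that $\alpha_0=d_x\theta$. By \eqref{link}, $|G(t)|\leq\const\|\theta\|_{t,p}\|\beta_0\|_{t,p'}$, which is again integrable.

In the critical case, $(n-k,p')=(k,p)$, so Lemma \ref{lem_theta} also applies to $\beta$. Call the resulting form $\eta$. The closed forms
\[
u=\alpha_0-d_x\theta,\qquad v=\beta_0-d_x\eta
\]
have no components with $I\subseteq\{2,\dots,m\}$, so each is the wedge product of $dx_1$ with another form. Since $m\neq1$, the same is true of $Qu$. Therefore $Qu\wedge v=0$, and \eqref{link} gives
\[
G(t)=\Lambda(d_x\theta,\beta_0)+\Lambda(u,d_x\eta)=\int_{\R^m}\theta\wedge\beta_0+(-1)^k\int_{\R^m}u\wedge\eta .
\]
The slice norms of $\theta$, $\beta_0$, $u$ and $\eta$ all belong to $L^2(0,\infty)$, so $G$ is integrable here as well.

Thus $\int_Y\alpha\wedge\beta=0$ in all cases, and Lemma \ref{lem_dual} finishes the proof.
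\end{proof}

\subsubsection*{Estimates on an arbitrary pinched manifold}
We now prove Theorem \ref{thm_known}. Let $M$ be $a$-pinched. In geodesic polar coordinates, its metric is $dr^2+g_r$, where $g_r$ is a metric on $S^m$. By the Hessian comparison theorem \cite{Pete}, the principal curvatures $\lambda_i$ of the sphere of radius $r$ lie in $[\coth r,\,a\coth(ar)]$.

Let $\gamma$ be a nonzero $j$-covector at a point of $S^m$, and let $N(r)$ be $|\gamma|_{g_r}^p$ times the volume density of $g_r$ at that point. Expanding $\gamma$ in a principal frame shows that $(\log N)'$ is a convex combination of the numbers
\[
\sum_{i\notin E}\lambda_i-(p-1)\sum_{i\in E}\lambda_i,\qquad|E|=j .
\]
Let $\|\cdot\|_r$ be the $L^p$ norm of $(S^m,g_r)$. As $a\coth(ar)-a$ is integrable on $[1,\infty)$, we obtain, for every $j$-form $\gamma$ on $S^m$ and $1\leq r\leq s$,
\begin{equation}\label{compare}
C^{-1}e^{\sigma_j(s-r)}\|\gamma\|_r^p\leq\|\gamma\|_s^p\leq Ce^{\tau_j(s-r)}\|\gamma\|_r^p,
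\end{equation}
where $C$ depends only on $n$, $p$ and $a$, and
\[
\sigma_j=(m-j)-(p-1)ja,\qquad\tau_j=(m-j)a-(p-1)j .
\]

For part (i), the hypothesis $a\leq\mu_1$ gives $\sigma_k\geq0$, hence $\sigma_{k-1}>0$. Let $\alpha=\alpha_0+dr\wedge\alpha_1$ belong to $Z^{k,p}(M)$, and put $\theta(r)=-\int_r^\infty\alpha_1(s)\,ds$ for $r\geq1$. By \eqref{compare} and \eqref{young}, this integral converges and $\theta$ is an $L^p$ form on $\{r>1\}$. Since $\alpha$ is closed, the distribution $\alpha_0(r)-d_{S^m}\theta(r)$ on $S^m$ is the same for almost every $r$. In degrees $k$ and $k-1$ we have $\|\cdot\|_1\leq\const\|\cdot\|_r$, so $\alpha_0(r)$ and $\theta(r)$ tend to zero in $L^p(S^m)$ along a sequence of such radii. The distribution is therefore zero, that is, $\alpha=d\theta$ on $\{r>1\}$.

Both $\chi(r)\theta$ and its differential are in $L^p$. Cutting off and mollifying shows that the class of $d(\chi(r)\theta)$ is zero. The remainder $\alpha-d(\chi(r)\theta)$ is a closed $L^p$ form with compact support in $M\cong\R^n$. Its mollifications are differentials of smooth compactly supported forms, because $H^k_c(\R^n)=0$ for $k<n$. Hence the class of $\alpha$ is zero.

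For part (ii), let $\theta$ and $\eta$ be smooth forms on $S^m$ of degrees $k-1$ and $n-k-1$, and set $\alpha=d(\chi(r)\theta)$ and $\beta=d(\chi(r)\eta)$. The inequality $a\mu_1<1$ says that $\tau_k<0$, so $\alpha\in L^p$ by \eqref{compare}. In the same way, $a\mu_2<1$ gives $\beta\in L^{p'}$. Since $\alpha\wedge\beta=0$ for $r\geq2$, Stokes' theorem yields
\[
\int_M\alpha\wedge\beta=\pm\int_{S^m}\theta\wedge d\eta .
\]
Take infinitely many forms $\eta_i$ with disjoint supports and $d\eta_i\neq0$, and let $\theta_i=*d\eta_i$ in the round metric. The resulting matrix is diagonal with nonzero diagonal entries, so the pairing has infinite rank. This proves Theorem \ref{thm_known}.

\subsubsection*{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm_main}]
By Lemma \ref{lem_dual} we may assume \eqref{normal}. Note that a $c$-pinched manifold is $a$-pinched whenever $c\leq a$.

(i) If $\mu<1$, then $\Hyp^n(-1)$ is an example, by Theorem \ref{thm_known}(ii). If $\mu\geq1$, then $l\geq1$ and $(p-1)k\mu=l$. Every $c\in(\mu,a]$ sufficiently close to $\mu$ satisfies the hypothesis of Lemma \ref{lem_nonzero}, and $X_c$ is $a$-pinched by Lemma \ref{lem_X}.

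(ii) If $\mu\geq1$, then $\Hyp^n(-1)$ is an example, by Theorem \ref{thm_known}(i). Otherwise $0<\mu<1$ and $c=1/\mu\leq a$. Then $Y$ is an example, by Lemmas \ref{lem_Y} and \ref{lem_zero}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_DS}]
For $p=2$ and $0<k\leq n/2$, formula \eqref{mu} gives $\mu=(n-k-1)/k$. When $n=2k$, this equals $(n-2)/n$. Both equivalences now follow from Theorems \ref{thm_known} and \ref{thm_main}.

Finally, let $n=2k\geq4$ and $a=n/(n-2)$. The manifold $Y$ is $a$-pinched and $\mathcal H^k(Y)=0$. For $1\leq j\leq k-1$ we have $a=k/(k-1)\leq(n-j-1)/j$, so $\mathcal H^j(Y)=0$ by Theorem \ref{thm_known}(i). Also $\mathcal H^0(Y)=0$, because the volume is infinite. The Hodge star accounts for the remaining degrees.
\end{proof}

\noindent\textit{Remark}. Let $n=2k\geq4$, and suppose that $b_i(t)=\lambda_it$ in \eqref{metric_Y}, with constants $1\leq\lambda_1\leq\dots\leq\lambda_m<2$. Let $J=\{2,4,\dots,2k-2\}$ and $J'=\{3,5,\dots,2k-1\}$. The sums of the $\lambda_i$ over $J$ and over $J'$ differ by at most $\lambda_m-\lambda_2<\lambda_1$. Hence, for $p=2$, all the weights $w_{J\cup\{i\}}$ with $i\notin J$ and $w_{J'\cup\{i\}}$ with $i\notin J'$ decay exponentially as $t\to\infty$. For $\varphi,\psi\in C_c^\infty(\R^m)$, the forms $d(\chi(t)\varphi\,dx_J)$ and $d(\chi(t)\psi\,dx_{J'})$ are therefore in $L^2$. Their pairing is $\pm\int_{\R^m}\varphi\,\partial_1\psi\,dx$, which has infinite rank, so \eqref{DS2} holds for this metric. Thus, for $n\geq6$, the constant $n/(n-2)$ cannot be reached with constant rates.

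\end{document}
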